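# The quotients of the group of area-preserving homeomorphisms of the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cristofaro-Gardiner, Humilière and Seyfaddini proved that the group $G$ of compactly supported area-preserving homeomorphisms of the two-disc is not simple. We determine its proper quotients: they are exactly the cotorsion abelian groups of cardinality at most the continuum. In particular, $G$ has subgroups of every finite index and is not generated by flows.

We also show that the abelianization of $G$ has torsion, and that modulo torsion it is isomorphic to $\mathbb Z^{\mathbb N}/\mathbb Z^{(\mathbb N)}$. The proofs use no Floer theory. They count large twists along geodesics in a family of Gromov hyperbolic graphs.

## 1. Introduction

### 1.1 The main theorem

Let $G=\mathrm{Homeo}_c(\mathbb D,\omega)$. The main theorem of [CHS] says that $G$ is not simple. By a classical argument, every non-trivial normal subgroup $N$ of $G$ contains $[G,G]$; see [CHS, Prop. 2.2]. So the theorem amounts to the non-vanishing of $G^{ab}=G/[G,G]$. We call $G/N$, for $N\neq\{1\}$, a **proper quotient**.

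**Question 1.1.** Which groups are proper quotients of $G$?

An abelian group $A$ is **cotorsion** if $\mathrm{Ext}(\mathbb Q,A)=0$. Equivalently, $\mathrm{Ext}(B,A)=0$ for every torsion-free $B$ [Fu, §54]. Divisible groups, abelian groups of finite exponent and the $\ell$-adic integers are cotorsion, while $\mathbb Z$ is not. Write $\mathfrak c$ for the cardinality of the continuum, and $\mathrm{Hameo}\subset G$ for the Oh–Müller group of hameomorphisms.

**Theorem 1.2.** *A group $A$ is isomorphic to a proper quotient of $G$ if and only if it is abelian, cotorsion and of cardinality at most $\mathfrak c$. For every such $A$ there is a homomorphism $G\to A$ whose restriction to $\mathrm{Hameo}$ is already onto.*

A homomorphism to $\mathbb Z/n$ kills all $n$-th powers, so we obtain the following.

**Corollary 1.3.** *The group $G$ has normal subgroups of every finite index. For $n\ge2$ it is not generated by $n$-th powers. In particular, some area-preserving homeomorphisms are not products of time-one maps of flows in $G$.*

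We can say more about the abelianization itself. Let $\mathrm{Tor}$ be its torsion subgroup.

**Theorem 1.4.**

(a) *$G^{ab}/\mathrm{Tor}\cong\mathbb Z^{\mathbb N}/\mathbb Z^{(\mathbb N)}$.*

(b) *$\mathrm{Tor}$ contains a direct sum of $\mathfrak c$ copies of $\mathbb Z/2$, represented by hameomorphisms.*

We do not determine $\mathrm{Tor}$ completely; see Section 7.

#### 1.1.1 Background

Non-simplicity was extended to the sphere in [CHS2, PS1] and to all compact surfaces in [CHMSS1]. It is proved in [CHMSS2] that the Calabi homomorphism extends to $G$, that $[G,G]$ is simple, and that $G^{ab}$ contains a copy of $\mathbb R$. Further normal subgroups are distinguished in [Bu, PS1]. Edtmair and Seyfaddini [ES] showed that all connected open surfaces give the same abelianization.

The homomorphisms built from spectral invariants take values in real vector spaces, so they detect neither finite quotients nor torsion. To our knowledge it was unknown whether $G^{ab}$ is divisible or torsion-free. By our results it is neither.

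The authors of [CHMSS2] define a normal subgroup $N(\mathbb D^2)\supset[G,G]$ and ask whether this inclusion is strict. Their subgroup is cut out of $\mathrm{Hameo}$ by the vanishing of Calabi and a growth bound on the homogeneous link quasimorphisms. A hameomorphism whose square lies in $[G,G]$ therefore belongs to it. Thus Theorem 1.4(b) shows that the inclusion is strict.

### 1.2 Idea of the proof

#### 1.2.1 Two results at a fixed scale

For a round disc $D\subset\mathbb D$, let $\mathcal U(D)\subset G$ be the set of maps that move every point by less than $\mathrm{radius}(D)/400$. We say that $f$ is **$\varepsilon$-small in $D$** if it is a product of autonomous Hamiltonian diffeomorphisms whose Hamiltonians are supported in $D$ and have total Hofer norm less than $\varepsilon$. Let $E=L^1([0,1];\mathbb Z)$, the group of integer-valued integrable functions with the $L^1$ norm.

**Theorem 1.5.** *Given $D$, a finite set $\mathcal F\subset G$ and $\varepsilon>0$, there are a map $q:G\to E$ and an element $f$, $\varepsilon$-small in $D$, such that:*

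1. *$\|q(gh)-q(g)-q(h)\|\le\varepsilon$ for all $g,h\in G$;*
2. *$q$ vanishes on $\mathcal F\cup\mathcal U(D)$;*
3. *$q(f)$ is the constant function $1$.*

The second result concerns commutator length, denoted $\mathrm{cl}$.

**Theorem 1.6.** *For each $D$ there is a constant $C$ with the following property. Let $F$ be a free group, $w\in[F,F]$, $\mathcal F\subset G$ a finite set and $\varepsilon>0$. Then there is a homomorphism $\rho:F\to\mathrm{Ham}_c(D)$ such that $\rho(w)$ is $\varepsilon$-small in $D$ and*
$$\mathrm{cl}_F(w)\le C\big(\mathrm{cl}_G(g\,\rho(w)\,u)+1\big)\qquad\text{for all }g\in\mathcal F,\ u\in\mathcal U(D).$$

#### 1.2.2 Proof of Theorem 1.2

Fix disjoint round discs $D_1,D_2,\dots$ converging to an interior point, with $\mathrm{diam}\,D_j<\mathrm{radius}(D_k)/400$ for $j>k$. If each $f_k\in G$ is supported in $D_k$, then $\prod_kf_k\in G$ and $\prod_{j>k}f_j\in\mathcal U(D_k)$. If moreover $f_k$ is $\varepsilon_k$-small in $D_k$ with $\sum\varepsilon_k<\infty$, then $\prod_kf_k$ is a hameomorphism.

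*Necessity.* We have $|G|=\mathfrak c$, and quotients of cotorsion groups are cotorsion. So it suffices to prove that $G^{ab}$ is cotorsion. The standard free resolution of $\mathbb Q$ shows that this means solving every system
$$x_k-(k+1)x_{k+1}=a_k,\qquad k\ge1,$$
in $G^{ab}$. By Fathi's fragmentation theorem, $G$ is generated by maps supported in topological discs of arbitrarily small area, and these are conjugate to maps supported in $D_k$; see [Fa] and the proof of [CHS, Prop. 2.2]. Hence $a_k$ has a representative $g_k$ supported in $D_k$. The classes $x_k$ of $\prod_{j\ge k}g_j^{\,j!/k!}$ solve the system.

*Sufficiency.* Choose $(q_k,f_k)$ inductively by Theorem 1.5, with
$$D=D_k,\qquad\varepsilon=2^{-k}/k!,\qquad\mathcal F=\Big\{\prod_{j<k}f_j^{n_j}:0\le n_j\le j!\Big\}.$$
Let $\mathcal A$ be the quotient of $E^{\mathbb N}$ by the sequences tending to $0$. This group is torsion-free, and $\Phi(g)=(q_k(g))_k$ defines a homomorphism $G\to\mathcal A$. If $0\le n_k\le k!$, then splitting the product at its $k$-th factor gives
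$$\Phi\Big(\prod_kf_k^{n_k}\Big)=(n_k)_k.\tag{1.1}$$

Fix a family of $\mathfrak c$ infinite sets $\Sigma\subset\mathbb N$ with pairwise finite intersections. By (1.1), their indicator sequences $\mathbf 1_\Sigma$ lie in $\Phi(\mathrm{Hameo})$. For every prime $\ell$,
$$\sum n_\Sigma\mathbf 1_\Sigma\in\ell\mathcal A\quad\Longrightarrow\quad\ell\text{ divides every }n_\Sigma.\tag{1.2}$$
Indeed, infinitely many terms of the sum are the constant function $n_\Sigma$. If $\ell\nmid n_\Sigma$, this function is at distance at least $1$ from $\ell E$.

By (1.2), the $\mathbf 1_\Sigma$ generate a free abelian group $\mathcal B$ of rank $\mathfrak c$, and $\mathcal A/\mathcal B$ is torsion-free. Let $A$ be cotorsion with $|A|\le\mathfrak c$. Any surjection $\mathcal B\to A$ extends to $\mathcal A$, since $\mathrm{Ext}(\mathcal A/\mathcal B,A)=0$. Compose the extension with $\Phi$. ∎

#### 1.2.3 Proof of Theorem 1.4

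(a) The group $M=G^{ab}/\mathrm{Tor}$ is torsion-free and cotorsion. Such a group is determined up to isomorphism by the rank of its maximal divisible subgroup and the dimensions of the spaces $M/\ell M$ [Fu, §§40, 54]. The group $\mathbb Z^{\mathbb N}/\mathbb Z^{(\mathbb N)}$ is of this kind, with all these invariants equal to $\mathfrak c$ [Fu, §42].

The map $\Phi$ factors through $M$, so (1.2) gives $\dim M/\ell M=\mathfrak c$. The class of $\prod_{k\in\Sigma}f_k^{k!}$ is divisible by every $n$: the factors with $k\ge n$ form an $n$-th power, and the others are products of time-one maps of flows. These $\mathfrak c$ classes are linearly independent by (1.1).

(b) Kharlampovich and Myasnikov proved that there are a free group $F$ and elements $w_k\in[F,F]$ with $\mathrm{cl}(w_k)\to\infty$ and $\mathrm{cl}(w_k^2)$ bounded ([KM, Thm. 3]; see also [BFI, §1.2]). Let $C_k$ be the constant of Theorem 1.6 for $D_k$. Passing to a subsequence, assume $\mathrm{cl}(w_k)\ge kC_k$.

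Choose $f_k=\rho_k(w_k)$ inductively by Theorem 1.6, with $\varepsilon=2^{-k}$ and with $\mathcal F$ the set of subproducts of $f_1\cdots f_{k-1}$. For $\Sigma\subset\mathbb N$ put $f_\Sigma=\prod_{k\in\Sigma}f_k$.

Each $f_k^2$ is a product of a fixed number of commutators of maps supported in $D_k$. Taking products over $k$ shows that $f_\Sigma^2\in[G,G]$. On the other hand, $\mathrm{cl}_G(f_\Sigma)\ge k-1$ for every $k\in\Sigma$. So $f_\Sigma\notin[G,G]$ when $\Sigma$ is infinite. As $\Sigma$ runs over the family fixed above, the classes of the $f_\Sigma$ are therefore independent over $\mathbb Z/2$. ∎

#### 1.2.4 Counting twists

It remains to prove Theorems 1.5 and 1.6. To each point $p$ we attach a hyperbolic graph $X_p$ of discs that contain $p$ and have roughly a prescribed area. A large twist in a thin annulus around such a disc forces geodesics of $X_p$ to pass near that disc. We count these twists. In a triangle they cancel in pairs, apart from boundedly many near the centre.

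Two features make the count exact enough to be reduced modulo $n$. We average over $p$ to give each twist a score, but count each twist only once. We then count the twists whose score exceeds a threshold $\tau$, and this $\tau$ is the variable of the space $E$.

The closest precedent for $X_p$ is the graph of area-balanced curves of Jia and Webb [JW], which refines the fine curve graph of [BHW]. Their quasimorphisms vanish on maps supported in small discs, whereas we need to detect such maps. Fine subsurface projections are studied in [JL]. We also borrow the following ideas:

- unicorn paths [HPW];
- annular projections and bounded geodesic images [MM];
- counting quasimorphisms [BF, BBF] and averaging over a base point [GG];
- the passage from quasimorphisms of small defect to a homomorphism [CHMSS2];
- the relation between infinite products and cotorsion groups [HH];
- the use of surfaces to bound commutator length [Cu].

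Theorem 1.6 may be compared with the recent embedding of a free group into Hofer's geometry in [PS2], although our maps have arbitrarily small Hofer norm.

#### Organization of the paper

Section 2 collects preliminaries. Section 3 introduces $X_p$ and Section 4 defines twisting. The count is constructed in Section 5. In Section 6 we compute it for explicit maps and prove Theorems 1.5 and 1.6. Section 7 lists open questions.

## 2. Preliminaries about hulls and hyperbolic graphs

From now on we rescale, so that $G$ is the group of area-preserving homeomorphisms of $\mathbb R^2$ supported in an open round disc $\Delta$, and $D\subset\Delta$ has area $12$. Area is denoted $|\cdot|$. The symbol $O(1)$ and the word "close" refer to universal constants, independent of $\Delta$. We write $s\approx t$ for $s-t=O(1)$.

### 2.1 Hulls

The **hull** $\widehat A$ of a compact set $A\subset\mathbb R^2$ is the union of $A$ and its bounded complementary components. Put $\mathrm{enc}(A)=|\widehat A|$. A simply connected open set contains the hull of each of its compact subsets.

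**Lemma 2.1.** *Let $A,B,C$ be compact.*

(a) *If $A\cap B$ is connected, then $\widehat{A\cup B}=\widehat A\cup\widehat B$.*

(b) *If $A,B,C$ are connected and share a point, then the hull of $A\cup B\cup C$ is the union of the hulls of $A\cup B$, $B\cup C$ and $A\cup C$.*

*Proof.* By Eilenberg's criterion, a point $z_0\notin A$ lies outside $\widehat A$ exactly when $z-z_0$ has a continuous logarithm on $A$. In (a), logarithms on $A$ and $B$ can be made to agree on $A\cap B$. In (b), normalize logarithms on the three pairwise unions to agree at the common point. They then agree on each of $A$, $B$ and $C$, so they glue. ∎

### 2.2 Hyperbolic graphs

Write $(x|y)_w=\frac12\big(d(x,w)+d(y,w)-d(x,y)\big)$. A graph is $c$-hyperbolic if
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-c$$
for all vertices $x,y,z,w$. We use three standard facts.

**(H1)** ([MS]; [Bo, Prop. 3.1].) Suppose each pair of vertices $x,y$ lies in a connected subgraph $\mathcal L(x,y)$. Suppose that $\mathcal L(x,y)$ has diameter at most $b$ when $d(x,y)\le1$, and always lies in the $b$-neighbourhood of $\mathcal L(x,z)\cup\mathcal L(z,y)$. Then the graph is hyperbolic, and $\mathcal L(x,y)$ is at bounded Hausdorff distance from any geodesic from $x$ to $y$. The constants depend only on $b$.

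**(H2)** (Frink; [BS, Lemma 2.2.5].) Let $v\ge0$ be symmetric, vanish exactly on the diagonal, and satisfy $v(x,z)\le2\max\{v(x,y),v(y,z)\}$. Let $\bar v(x,y)$ be the infimum of $\sum v(x_j,x_{j+1})$ over finite chains from $x$ to $y$. Then $\bar v$ is a metric and $v/4\le\bar v\le v$.

**(H3)** In a $c$-hyperbolic graph, suppose that $(x_{j-1}|x_{j+1})_{x_j}\le b$ and $d(x_j,x_{j+1})>2(b+c)$ for all $j$. Then, for $j<k$,
$$d(x_j,x_k)\ge\sum_{s=j}^{k-1}d(x_s,x_{s+1})-2(k-j-1)(b+c).$$
Indeed, induction on $k$ gives $(x_j|x_{k+1})_{x_k}\le b+c$.

## 3. The graph of discs around a point

For $p\in\mathbb R^2$, let $X_p$ be the following graph. Its vertices are the bounded, connected, simply connected open sets $V\ni p$ with $1<|V|<10$. Two vertices are joined when one contains the other. Denote the distance by $d_p$. Each $g\in G$ induces an isomorphism $X_p\to X_{g(p)}$.

### 3.1 Hyperbolicity

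**Proposition 3.1.** *The graph $X_p$ is connected and hyperbolic, with a universal constant.*

A **body** is a connected compact polyhedron $B\ni p$ with $1<\mathrm{enc}(B)<10$. Small regular neighbourhoods of $\widehat B$ are vertices, and any vertex containing $B$ contains all sufficiently small ones. So the vertices containing $B$ form a non-empty set $[B]$ of diameter at most $2$. We measure distances to $B$ by means of $[B]$. If $B\subset B'$, then $[B']\subset[B]$, so nested bodies are close.

A **gate** is a pair $(Z,W)$ of connected polygonal graphs such that:

- $p\in Z$;
- $W$ is the union of $Z$ and an arc meeting $Z$ exactly in its endpoints;
- $\mathrm{enc}(Z)\le1<\mathrm{enc}(W)$.

A body $B$ is **adapted** to the gate if $B=\widehat B\supset Z$, the set $B\cap W$ is connected, and $2<|B|\le6$.

**Lemma 3.2.**

(a) *Let $(Z,W)$ and $(Z',W')$ be gates, possibly equal, made of subgraphs of one plane graph in which their arcs are edges. If $\mathrm{enc}(Z\cup Z')\le3$, then some body is adapted to both.*

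(b) *For each gate $(Z,W)$ there is a body $B_0\subset\widehat W$ that is close to all adapted bodies.*

*Proof.* (a) Choose a vertex on the boundary of the unbounded face of $W\cup W'$. It belongs to $Z\cup Z'$. Let $B$ be $\widehat{Z\cup Z'}$ together with a polygonal disc of area $5/2$ that lies in this face, apart from touching that vertex. Then $B=\widehat B$ by Lemma 2.1(a), and $5/2\le|B|\le11/2$. The interior of each of the two arcs is either contained in $B$ or disjoint from it. So $B$ is adapted to both gates.

(b) Let $B$ be adapted. If $\mathrm{enc}(W)\le3$, take $B_0=W$. By Lemma 2.1(a), $B\cup W$ is a body, and it contains both $B$ and $B_0$.

Suppose that $\mathrm{enc}(W)>3$. The complement of $\widehat Z\cup W$ has a bounded component $P^+$, of area greater than $2$, and an unbounded component $P^-$. Let $v$ be an endpoint of the arc. Choose polygonal discs $F^\pm\subset P^\pm\cup\{v\}$ of area $3/2$ containing $v$. Put $B_0=Z\cup F^+$.

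The closed sets $B^\pm=B\setminus P^\mp$ have connected union $B$ and connected intersection $\widehat Z\cup(B\cap W)$. Hence both are connected. One of them, say $B^\sigma$, has area greater than $1$, and it meets $F^{-\sigma}$ only at $v$. By Lemma 2.1(a), all terms of the chain
$$B\supset B^\sigma\subset B^\sigma\cup F^{-\sigma}\supset Z\cup F^{-\sigma}\subset Z\cup F^+\cup F^-\supset B_0$$
are bodies. ∎

Each gate thus has a location in $X_p$, well defined up to bounded distance. Gates as in (a) are close to each other. A gate is also close to every vertex containing $W$.

*Proof of Proposition 3.1.* For each vertex $V$ choose a polygonal path in $V$ that starts at $p$ and whose image is a body. Call it the **probe** of $V$.

Let $\alpha,\beta$ be the probes of $V,V'$. Subdivide $\alpha\cup\beta$ into a graph with straight edges in which both are edge paths. Let $\alpha_i$ and $\beta_j$ be the unions of their first $i$ and $j$ edges, with $\alpha_0=\beta_0=\{p\}$. Call $(i,j)$ **light** if $\mathrm{enc}(\alpha_i\cup\beta_j)\le1$, and **heavy** otherwise.

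A **step** is a pair of neighbouring lattice points, one light and one heavy. The edge added at a step must close a cycle, so each step defines a gate. If we refine the subdivision, this gate $(Z,W)$ is replaced by a gate $(Z^*,W)$ with $Z^*\supset Z$. The two are close, since a body adapted to the second is adapted to the first.

*Connectedness.* The light points form a lower set containing $(0,0)$. The steps therefore form a staircase from one axis to the other. Its two end gates have $W\subset V$ and $W\subset V'$ respectively, so they are close to $V$ and $V'$.

Consecutive steps are sides of a lattice square in which $(i,j)$ is light and $(i+1,j+1)$ is heavy. We claim that their gates $(Z,W)$ and $(Z',W')$ are close. If $Z$ and $Z'$ are nested, Lemma 3.2(a) applies. Otherwise
$$Z=\alpha_i\cup\beta_{j+1},\qquad Z'=\alpha_{i+1}\cup\beta_j,\qquad W=W'=Z\cup Z'.$$
If $Z\cap Z'$ is connected, then $\mathrm{enc}(Z\cup Z')\le2$ and Lemma 3.2(a) applies again. If not, the two new edges end at a common vertex outside $Z_0=\alpha_i\cup\beta_j$. Then $(Z_0,W)$ is a gate, and any body adapted to either of our gates is adapted to it. This proves the claim.

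Let $\mathcal L(V,V')$ be the subgraph spanned by a neighbourhood, of large universal radius, of $V$, $V'$ and the locations of all steps in all subdivisions. We have shown that it is connected.

*Adjacent vertices.* If $V\subset V'$, then every gate has $W\subset V'$. So $\mathcal L(V,V')$ has bounded diameter.

*Slim triangles.* Let $\gamma$ be the probe of a third vertex. Take a step of $(\alpha,\beta)$, refine to a subdivision of $\alpha\cup\beta\cup\gamma$, and let $Z=\alpha_i\cup\beta_j$ be its light graph. Let $k$ be maximal such that $\alpha_i\cup\gamma_k$ and $\beta_j\cup\gamma_k$ both enclose area at most $1$.

Passing from $k$ to $k+1$ is a step of $(\alpha,\gamma)$ or of $(\beta,\gamma)$. Lemma 2.1(b) gives $\mathrm{enc}(\alpha_i\cup\beta_j\cup\gamma_k)\le3$, so this step is close to the given one by Lemma 3.2(a). Now apply (H1). ∎

### 3.2 Distant vertices

Let $O_0\subset O$ be discs concentric with $D$, with $O_0$ open of area $1.001$ and $O$ closed of area $1.009$. Choose disjoint smooth closed discs $H_1,H_2\subset O_0$ and $H_3\subset\mathrm{int}\,D\setminus O$. We require that $|H_1|=0.97$, and that the four-holed sphere $P$ obtained from $\overline D$ by removing their interiors have area less than $0.03$. Then $|H_3|>10$. Put $H=\mathrm{int}\,H_1$.

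**Lemma 3.3.** *Let $\phi$ be an area-preserving diffeomorphism supported in the interior of $P$. The number $\delta=d_p(O_0,\phi(O_0))$ does not depend on $p\in H$. It is arbitrarily large for suitable $\phi$.*

*Proof.* Area-preserving maps supported in $H$ act transitively on $H$ and preserve both vertices. This gives the first claim.

An arc in $P$ joining two different boundary components has a slope, which is a vertex of the Farey graph. Disjoint arcs have slopes at distance at most $2$. For a vertex $V$ of $X_p$, let $\pi(V)$ be the set of slopes of such arcs contained in $V$. It is non-empty because $|V|>1>|H_1\cup P|$.

Consider two such arcs in $V$. Their hull lies in $V$, so it misses a point of $H_3$. A path from that point to infinity avoiding the hull contains a third such arc, disjoint from both. Thus $\pi(V)$ has diameter at most $4$.

Since $V\subset V'$ implies $\pi(V)\subset\pi(V')$, the map $\pi$ is coarsely Lipschitz. Products of Dehn twists of $P$ have area-preserving representatives, and they move a given slope arbitrarily far. ∎

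## 4. Twisting

### 4.1 Windows

A **window** is a topological embedding $e:(\mathbb R/\mathbb Z)\times[0,1]\to\mathbb R^2$ with the following properties. The curve $e(\cdot,0)$ is the inner boundary and runs counterclockwise. The open discs $K_e\subset U_e$ bounded by the two boundary curves satisfy
$$1<|K_e|,\qquad|\overline{U_e}|<1.01.$$
The group $G$ acts on windows by composition. A round window carries its polar parametrization.

Two windows are **parallel**, written $e\parallel e'$, if $K_e\subset\overline{U_{e'}}$ and $K_{e'}\subset\overline{U_e}$.

If $p\in K_e$, we write $e$ for the vertex $K_e$ of $X_p$. A closed Jordan domain of area less than $10$ has arbitrarily small open disc neighbourhoods. So any two vertices contained in it are at distance at most $2$.

A **crossing** of $e$ is a path in the annulus from the inner boundary to the outer one. Let $\theta_e(\alpha)\in\mathbb R$ be the total change of the first coordinate along a crossing $\alpha$.

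**Lemma 4.1.** *If the hull of the union of two crossings $\alpha,\beta$ does not contain $K_e$, then $|\theta_e(\alpha)-\theta_e(\beta)|<2$.*

*Proof.* Suppose that the difference is at least $2$. Comparing endpoints in the universal cover, a lift of $\alpha$ meets two consecutive lifts of $\beta$. So $\alpha\cup\beta$ contains a loop that winds around $K_e$. ∎

For $x\in G$, an **$x$-segment** is the image under $x$ of a straight segment. Let $\theta_e(x)$ be the supremum of $\theta_e$ over the crossings that are $x$-segments. By Lemma 4.1, all these values lie within $2$ of $\theta_e(x)$. Define
$$\mathrm{tw}_e(x,y)=\theta_e(y)-\theta_e(x).$$
This is additive, and $\mathrm{tw}_{ge}(gx,gy)=\mathrm{tw}_e(x,y)$. Lemma 4.1 also gives:

**(4.1)** If an $x$-segment and a $y$-segment both run from $K_e$ to the complement of $U_e$, and together enclose area at most $1$, then $|\mathrm{tw}_e(x,y)|\le6$.

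### 4.2 Twisting and geodesics

Let $S(p)$ be the interior of the $3\times3$ block of squares of the grid $\frac12\mathbb Z^2$ centred on the half-open square containing $p$. It has area $9/4$. For $x\in G$ put
$$x_p=x\big(S(x^{-1}(p))\big).$$
This is a vertex of $X_p$, which we also denote by $x$. We have $d_{g(p)}(gx,gy)=d_p(x,y)$. If $p$ lies outside the $2$-neighbourhood $\Delta'$ of $\Delta$, then $x_p=S(p)$ for all $x$.

**Lemma 4.2.** *If $g$ moves points by less than $1/100$, then $d_p(x,xg)\le2$ and $|\mathrm{tw}_e(x,xg)|\le6$ for all $x,p,e$. For any fixed $g\in G$, both quantities are bounded independently of $x,p,e$.*

*Proof.* By equivariance we may take $x=1$. Both $S(p)$ and $g_p$ lie in the open square of side $3$ centred at $p$, which gives the first bound.

For the second, choose $p\in K_e$ and $p'\in S(p)\setminus U_e$. The $g$-segment from $p$ to $p'$ stays within $1/50$ of the straight one, so (4.1) applies.

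By the Alexander isotopy, every $g\in G$ is a finite product of maps moving points by less than $1/100$. ∎

**Proposition 4.3.** *There is a universal integer $c\ge10$ such that $X_p$ is $c$-hyperbolic and, whenever $p\in K_e$,*
$$(x|y)_e>c\ \text{ in }X_p\quad\Longrightarrow\quad|\mathrm{tw}_e(x,y)|\le c.$$

*Proof.* We may assume that $x_p$ and $y_p$ are at distance greater than $3$ from $e$. Then neither contains $K_e$, and neither of their probes is contained in $U_e$. Let $\alpha,\beta$ be the probes, stopped when they first reach $\partial U_e$.

The path $\alpha$ contains a crossing, and so does the $x$-segment joining its endpoints. Both lie in the simply connected set $x_p$. By Lemma 4.1, the crossing in $\alpha$ has $\theta_e$ within $4$ of $\theta_e(x)$. The same holds for $\beta$ and $y$.

If $\mathrm{enc}(\alpha\cup\beta)\le1$, Lemma 4.1 gives $|\mathrm{tw}_e(x,y)|\le10$. Otherwise some step of the two probes has $W\subset\alpha\cup\beta\subset\overline{U_e}$. Then $\mathcal L(x_p,y_p)$ passes close to $e$. By (H1) so does a geodesic, and hence $(x|y)_e=O(1)$. ∎

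### 4.3 Radial twists

In polar coordinates about the centre of $D$, the **twist with profile $\chi$** is
$$R(r,\vartheta)=(r,\vartheta+2\pi\chi(r)).$$
Here $\chi$ is smooth, equals an integer near $0$, and vanishes outside $O$. Round windows below are concentric with $D$.

**Lemma 4.4.**

(a) *For every window $e$ there are $r\le r'$ with $\mathrm{tw}_e(1,R)\approx\chi(r')-\chi(r)$. If $e$ is round, we may take its two radii.*

(b) *If $R$ is supported in a round window $e'$ and $|\mathrm{tw}_e(1,R)|>6$, then $e\parallel e'$.*

*Proof.* (a) The round case is immediate. In general, take an outward radial ray and the $R$-image of another such ray, both starting in $K_e$. By Sard's theorem we may take them transverse. They contain crossings $\alpha,\beta$, along both of which the radius increases.

We compute the algebraic intersection number of $\alpha$ and $\beta$ up to $O(1)$ in two ways. In the chart $e$ it is $\theta_e(\beta)-\theta_e(\alpha)$. In polar coordinates it is $\chi(r')-\chi(r)$, where $[r,r']$ is the common range of radii of the two crossings; take $r=r'$ if this range is empty. The signs agree, since both charts consist of a counterclockwise coordinate and an outward one.

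(b) If $K_e\not\subset\overline{U_{e'}}$, an outward ray from a point of $K_e\setminus\overline{U_{e'}}$ is fixed by $R$. This contradicts (4.1). So $K_e\subset\overline{U_{e'}}$, and $K_e$ meets $K_{e'}$ for reasons of area. If $K_{e'}\not\subset\overline{U_e}$, a segment in $K_{e'}$ crosses $e$ and is fixed by $R$. This again contradicts (4.1). ∎

## 5. Counting large twists

Fix a countable subgroup $\Gamma\subset G$ and a countable $\Gamma$-invariant set $\mathcal W$ of windows. No constant below depends on these choices. In this section all maps lie in $\Gamma$ and all windows lie in $\mathcal W$.

Countability serves only to ensure measurability. For fixed vertices $V,V'$, the condition $d_p(V,V')\le n$ is open in $p$. Also, $x_p$ takes countably many values, on a Borel partition. Hence all functions of $p$ below are Borel.

### 5.1 Events and scores

For $i\in\mathbb Z\setminus\{0\}$ put $L_i=10^{|i|+1}c$. An **event** is a window $e$ together with a **type** $i$. We often denote it by $e$ alone.

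Let $p\in K_e$, $L=L_i$ and $\epsilon=\mathrm{sign}(i)$. A pair $(x,y)$ is **good** for the event at $p$ if:

- **(G1)** $d_p(x,e)>8c$ and $d_p(y,e)>8c$;
- **(G2)** $\epsilon\,\mathrm{tw}_e(x,y)\ge L$;
- **(G3)** every window $e'$ with $p\in K_{e'}$ and $d_p(e,e')\le4c$ satisfies $-0.8L\le\epsilon\,\mathrm{tw}_{e'}(x,y)\le2L$, and is parallel to $e$ if $\epsilon\,\mathrm{tw}_{e'}(x,y)\ge L/2$.

On $\Gamma$, put $v(x,x')=2^{-(x|x')_e/c}$ for $x\ne x'$ and $v(x,x)=0$, the Gromov product being taken in $X_p$. Let $\bar v$ be the metric given by (H2). Define
$$s_e^p(x,y)=\max\Big\{0,\ 1-2^{10}\inf_{(x',y')\text{ good}}\big(\bar v(x,x')+\bar v(y,y')\big)\Big\},$$
with value $0$ if there is no good pair. The **score** of the event is
$$\sigma_e(x,y)=\int_{K_e}s_e^p(x,y)\,dp.$$
Scores are $\Gamma$-invariant. They are unchanged if we exchange $x$ and $y$ and replace $i$ by $-i$. Since $\bar v\le v$,
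$$|s_e^p(x,y)-s_e^p(x,z)|\le2^{10}\,2^{-(y|z)_e/c}.\tag{5.1}$$

For a fixed pair $(x,y)$, let $A_e=\{p\in K_e:s_e^p(x,y)>0\}$.

**Lemma 5.1.** *Let $e$ be an event of type $i$, and let $p\in A_e$.*

(a) *We have $|\mathrm{tw}_e(x,y)|\ge0.98L_i$, $(x|y)_e\le c$ and $p\in\Delta'$.*

(b) *Let $e'$ be another event with $p\in A_{e'}$. If $d_p(e,e')\le4c$, then $e$ and $e'$ are parallel and of the same type. This applies in particular when $d_p(x,e)=d_p(x,e')$.*

*Proof.* There is a good pair $(x',y')$ with $v(x,x')<2^{-8}$ and $v(y,y')<2^{-8}$. Thus $(x|x')_e>8c$ and $(y|y')_e>8c$; when $x=x'$ or $y=y'$, this is (G1). By Proposition 4.3, every window $e'$ as in (G3) satisfies
$$|\mathrm{tw}_{e'}(x,y)-\mathrm{tw}_{e'}(x',y')|\le2c\le L_i/50.$$

(a) The first claim follows from (G2), and the second from Proposition 4.3. If $p\notin\Delta'$, then $x_p=y_p$ and $(x|y)_e=d_p(x,e)>8c$, a contradiction.

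(b) Let $j$ be the type of $e'$. Then $0.98L_j\le|\mathrm{tw}_{e'}(x,y)|\le2.02L_i$, and symmetrically, so $|i|=|j|$. The lower bound in (G3) excludes $j=-i$. The last clause of (G3) then gives $e'\parallel e$.

Finally, suppose that $d_p(x,e)=d_p(x,e')=n$. By (a), both $(e|y)_x$ and $(e'|y)_x$ are at least $n-c$. Hence $(e|e')_x\ge n-2c$, that is, $d_p(e,e')\le4c$. ∎

### 5.2 The graph of events

Call an event **active** for $(x,y)$ if its score exceeds $0.7$. In that case $|A_e|>0.7$ and $|K_e\setminus A_e|<0.31$.

Parallelism is an equivalence relation on the active events of each type. To see this, let $e\parallel e'\parallel e''$. The sets $A_e$ and $A_{e''}$ lie in $\overline{U_{e'}}$, so they share a point $p$. There $d_p(e,e'')\le2$, and Lemma 5.1(b) gives $e\parallel e''$.

We call the equivalence classes simply **classes**. Lemma 5.1(b) implies:

**(5.2)** For fixed $p$, active events $e$ from different classes with $p\in A_e$ have different integer values of $d_p(x,e)$.

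These values are at most $d_p(x,y)+c$. Integrating over $\Delta'$ and using Lemma 4.2, we see that there are only finitely many classes.

Fix $\lambda\ge2$. Two events are **adjacent** if
$$\big|\{p\in K_e\cap K_{e'}:d_p(e,e')\le\lambda\}\big|>0.9.$$
Parallel events are adjacent.

For $\tau\in J=(0.8,0.9)$, define a graph $\mathcal K_\tau(x,y)$ as follows. Its vertices are the classes containing an event of score greater than $\tau$. Two distinct vertices are joined if they contain adjacent events, both of score greater than $\tau$. We say that these events **represent** the vertex or the edge. A **cell** is a vertex or an edge.

Each class $\kappa$ contains events adjacent to events of at most $5\lambda+11$ classes. Indeed, fix $e\in\kappa$, and let an active event $e'$ be adjacent to some event of $\kappa$. Then $d_p(e,e')\le\lambda+2$ on a subset of $A_{e'}\cap K_e$ of area greater than $1/2$. By (5.2), each $p\in K_e$ serves at most $2\lambda+5$ classes. Integrating over $K_e$ gives the bound.

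### 5.3 Triangles

Let $x,y,z\in\Gamma$, and consider the graphs on the three sides $(x,y)$, $(y,z)$ and $(z,x)$. Cells on two different sides are **matched** if they are represented by the same windows with opposite types.

A cell is matched with at most one cell on each other side, because its representatives are parallel. If two edges are matched, so are their endpoints. Call a cell **lost** unless it is matched with exactly one cell, which in turn is matched with no other.

**Proposition 5.2.** *There is a constant $C_0$, depending only on $\Delta$ and $\lambda$, such that for every triangle*
$$\int_J\#\{\text{lost cells}\}\,d\tau\le C_0.$$

*Proof.* Call a cell irregular if it is not matched with exactly one cell. The lost cells are at most three times as numerous as the irregular ones. By symmetry, it suffices to count the irregular cells on the side $(x,y)$.

For an active event $e$ and $p\in A_e$, put $t_p(e)=d_p(x,e)-(y|z)_x$. The triangle inequality and Lemma 5.1(a) give
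$$(y|z)_e\ge-t_p(e),\qquad(x|z)_e\ge t_p(e)-2c.\tag{5.3}$$

Say that $e$ is on the **$x$-leg** if $|\mathrm{tw}_e(z,y)|\le c$, and on the **$y$-leg** if $|\mathrm{tw}_e(x,z)|\le c$. It cannot be on both, by Lemma 5.1(a). By (5.3) and Proposition 4.3, $t_p(e)<-c$ puts it on the $x$-leg, and $t_p(e)>3c$ puts it on the $y$-leg. Consequently $t_p(e)\le3c$ throughout $A_e$ for an event on the $x$-leg, and $t_p(e)\ge-c$ throughout $A_e$ for an event on the $y$-leg.

*Step 1: The centre.* Call a class **central** if it contains an event $e$ such that $|t_p(e)|\le\lambda+3c$ on a subset of $A_e$ of area at least $1/4$. By (5.2), there are at most $4(2\lambda+6c+1)|\Delta'|$ central classes. The number of edges meeting them is therefore bounded as well.

Every event of a non-central class lies on a leg. Suppose that adjacent active events $e,e'$ lie on the $x$-leg and the $y$-leg respectively. Then $d_p(e,e')\le\lambda$ on a subset of $A_e\cap A_{e'}$ of area greater than $0.9-0.62>1/4$. On this subset $-c-\lambda\le t_p(e)\le3c$, so the class of $e$ is central.

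It follows that each non-central class lies on a single leg. So does each edge joining two non-central classes.

*Step 2: The legs.* By symmetry, consider the non-central classes on the $x$-leg. Their events are not active for $(z,y)$, so their cells can only be matched on the side $(z,x)$. For such a class $\kappa$, put
$$\mathrm{err}(\kappa)=\sup_{e\in\kappa}\big(\sigma_e(x,y)-\sigma_e(x,z)\big)_+.$$
Choose one event $e$ in each of these classes. By (5.1), (5.3) and (5.2),
$$\sum_e\big(\sigma_e(x,y)-\sigma_e(x,z)\big)_+\le\int_{\Delta'}\ \sum_{e:\,p\in A_e}2^{10+t_p(e)/c}\,dp\le|\Delta'|\sum_{n\ge0}2^{13-n/c}.$$
The same bound therefore holds for $\sum_\kappa\mathrm{err}(\kappa)$.

Let $s$ be the supremum of the scores in $\kappa$. The vertex $\kappa$ is absent for $\tau\ge s$, and is matched for $\tau<s-\mathrm{err}(\kappa)$. So it is irregular for a set of thresholds of measure at most $\mathrm{err}(\kappa)$.

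For an edge between $\kappa$ and $\kappa'$, let $s$ be the supremum, over adjacent pairs of their events, of the smaller score. The same argument gives measure at most $\mathrm{err}(\kappa)+\mathrm{err}(\kappa')$. Summing, and using the bound on valence, completes the proof. ∎

## 6. The count for words in twists

### 6.1 The computation

**Proposition 6.1.** *There is a universal $\lambda$ with the following property. Let $w=s_{a_1}^{\epsilon_1}\cdots s_{a_n}^{\epsilon_n}$ be a word in the free group on $s_1,\dots,s_m$, with $\epsilon_j=\pm1$ and $a_j\ne a_{j+1}$. Let $\varepsilon>0$, and let $i_0$ be sufficiently large.*

*Then there are a homomorphism $\rho$ from this free group to $\mathrm{Ham}_c(D)$ and windows $e_1,\dots,e_n$ such that $f=\rho(w)$ is $\varepsilon$-small in $D$ and the following holds. Whenever $f\in\Gamma$ and all $e_j\in\mathcal W$, and for every $\tau\in J$, the vertices of $\mathcal K_\tau(1,f)$ whose type satisfies $|i|>i_0$ span a path. This path has $n$ vertices, of successive types $\epsilon_j(i_0+a_j)$.*

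*Proof.* Throughout the proof $p\in H$. All maps constructed fix $H$ pointwise. For such a map $h$, the vertex $h_p$ is close to $h(O_0)$, and to every window $e$ with $p\in K_e\subset h(O)$. Indeed, $S(p)$ and $O_0$ both lie in the square of side $3$ centred at $p$.

Fix $\phi$ as in Lemma 3.3, with $\delta$ much larger than the universal constants that occur below. Put $\lambda=3\delta$. Let $e_0$ be the round window between $O_0$ and $O$.

*Step 1: The conjugating maps.* Let $T$ be a twist supported in $e_0$ whose profile goes from $-1$ to $0$. Put $\psi_0=1$, and $\psi_a=T^{aN}\phi$ for $1\le a\le m$. Since $T$ preserves $O_0$,
$$d_p(1,\psi_a)\approx d_p(e_0,\psi_a)\approx\delta\qquad(a\ge1).$$
By Lemmas 4.2 and 4.4(a), $\mathrm{tw}_{e_0}(\psi_a,\psi_b)$ differs from $(b-a)N$ by an amount bounded independently of $N$. Fix $N$ large. Then Proposition 4.3 gives $(\psi_a|\psi_b)_{e_0}\le c$, and hence
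$$d_p(\psi_a,\psi_b)\approx2\delta\qquad(1\le a<b\le m).$$
By Lemma 4.2, there is $M$ such that $|\mathrm{tw}_e(x,x\psi_a^{-1}\psi_b)|\le M$ for all $x,e$ and $0\le a,b\le m$. We take $i_0$ so large that $L_{i_0}$ is much larger than $(n+1)(M+6)$.

*Step 2: The twists.* Let $L=L_{i_0+a}$. Choose a profile $\chi$, supported in a very thin part of $e_0$, that first decreases from $0$ to $-\frac34L$, then increases to $\frac34L$, and then decreases to $0$. Let $R_a$ be the resulting twist. Let $e^a$ be the round window on which $\chi$ increases, and take $\chi$ constant near its two radii.

The radial Hamiltonian of $R_a$ has Hofer norm at most a constant times $L$ times the width of the support of $\chi$. We can therefore make this norm less than $\varepsilon/n$. Define $\rho(s_a)=\psi_aR_a\psi_a^{-1}$. Then $f$ is $\varepsilon$-small in $D$.

For $\epsilon=\pm1$ and every window $e$, we claim that:

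- **(i)** $-\frac34L-O(1)\le\epsilon\,\mathrm{tw}_e(1,R_a^\epsilon)\le\frac32L+O(1)$;
- **(ii)** $\epsilon\,\mathrm{tw}_{e^a}(1,R_a^\epsilon)\approx\frac32L$;
- **(iii)** $\epsilon\,\mathrm{tw}_e(1,R_a^\epsilon)\le O(1)$ unless $e\parallel e^a$.

The first two claims are Lemma 4.4(a). For the third, write $R_a=R^+R^-$, where $R^+$ is a twist supported in $e^a$ and $R^-$ has non-increasing profile. Then
$$\mathrm{tw}_e(1,R_a)=\mathrm{tw}_e(1,R^+)+\mathrm{tw}_{(R^+)^{-1}e}(1,R^-).$$
Apply Lemma 4.4(b) to the first term and Lemma 4.4(a) to the second. The case $\epsilon=-1$ follows from $\mathrm{tw}_e(1,R_a^{-1})=-\mathrm{tw}_{R_ae}(1,R_a)$, since $R_a$ preserves concentric discs.

*Step 3: Distances.* Put $a_0=a_{n+1}=0$, $R_{(0)}=1$, and $R_{(j)}=R_{a_j}^{\epsilon_j}$ for $1\le j\le n$. Define
$$h_0=1,\qquad h_{j+1}=h_j\,R_{(j)}\,\psi_{a_j}^{-1}\psi_{a_{j+1}},\qquad e_j=h_je^{a_j}.$$
Then $h_{n+1}=f$. Since $R_{(j)}$ preserves $O_0$, Step 1 shows that $d_p(h_j,h_{j+1})\approx2\delta$ for $1\le j<n$, and $d_p(h_j,h_{j+1})\approx\delta$ for $j=0,n$.

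Put $\Theta_j(e)=\mathrm{tw}_e(h_j,h_jR_{(j)})$. Then
$$|\mathrm{tw}_e(h_j,h_{j+1})-\Theta_j(e)|\le M.$$

For $1\le j\le n$, say that $e$ is **attached** to $j$ if $K_e\subset h_j(O)$. By Lemma 4.4(b), $|\Theta_j(e)|\le6$ unless $e$ is attached to $j$. If $e$ is attached to $j$, then $K_e$ meets $H$, and $e$ is close to $h_j$ in $X_p$ for each $p\in K_e\cap H$.

The window $e_j$ is attached to $j$, so it is not attached to $j-1$. By (ii), $|\mathrm{tw}_{e_j}(h_{j-1},h_{j+1})|>c$. Proposition 4.3 then gives $(h_{j-1}|h_{j+1})_{h_j}=O(1)$. By (H3), for $1\le j<k\le n$,
$$d_p(h_j,h_k)\ge(k-j)\big(2\delta-O(1)\big),\tag{6.1}$$
and each of $h_1,\dots,h_n$ is at distance at least $\delta-O(1)$ from both $1$ and $f$. In particular, every window is attached to at most one index.

*Step 4: The events.* Summing over $j$, we find that up to an error $(n+1)(M+6)$, the number $\mathrm{tw}_e(1,f)$ equals $\Theta_j(e)$ if $e$ is attached to $j$, and equals $0$ if $e$ is not attached to any index.

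Give $e_j$ the type $\epsilon_j(i_0+a_j)$. We check that $(1,f)$ is good for this event at every $p\in H$. Condition (G1) was proved in Step 3, and (G2) follows from (ii). By (6.1), a window within distance $4c$ of $e_j$ is attached to no index other than $j$. So (G3) follows from (i) and (iii).

Hence $e_j$ has score at least $|H|=0.97$. By (6.1), these $n$ events lie in distinct classes.

Conversely, let $e$ be an active event whose type satisfies $|i|>i_0$. By Lemma 5.1(a), it is attached to some $j$. The set $A_e\subset h_j(O)$ has area greater than $0.7$, so it contains a point $p\in H$. There $d_p(e,e_j)\le2$, and Lemma 5.1(b) puts $e$ in the class of $e_j$.

Finally, $e_j$ and $e_{j+1}$ are adjacent, because their distance is $2\delta+O(1)<\lambda$ on all of $H$. If $|j-k|\ge2$, events attached to $j$ and $k$ are at distance at least $4\delta-O(1)>\lambda$ at all their common points in $H$. Since $|h_j(O)\setminus H|<0.9$, they are not adjacent. ∎

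We fix this $\lambda$ from now on. Given a finite set $\mathcal F\subset G$, Lemmas 4.2 and 5.1(a) allow us to take $i_0$ so large that:

**(6.2)** If $g\in\mathcal F$, or if $g$ moves points by less than $1/100$, then $(1,g)$ has no active event whose type satisfies $|i|>i_0$.

After our rescaling, the maps in $\mathcal U(D)$ move points by less than $1/200$.

### 6.2 Proof of Theorem 1.5

Apply Proposition 6.1 to $w=s_1\cdots s_m$. Let $\Gamma$ be a countable $C^0$-dense subgroup of $G$ containing $f$ and $\mathcal F$, and let $\mathcal W$ be the union of the $\Gamma$-orbits of the $e_j$. Put $I=\{i_0+1,\dots,i_0+m\}$. Give $I\times J$ its uniform probability measure, and so identify $L^1(I\times J;\mathbb Z)$ with $E$.

For $g\in\Gamma$, let $q(g)(i,\tau)$ be the number of vertices of type $i$ in $\mathcal K_\tau(1,g)$, minus the number of vertices of type $-i$. Then $q(f)=1$. By (6.2), $q$ vanishes on $\mathcal F$ and on the elements of $\Gamma$ that move points by less than $1/100$.

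Consider the triangle $(1,g,gh)$. By equivariance, its sides contribute $q(g)$, $q(h)$ and $-q(gh)$. The vertices that are not lost cancel in pairs. So Proposition 5.2 gives
$$\|q(gh)-q(g)-q(h)\|\le\eta:=10\,C_0/m.$$

We extend $q$ to $g\in G\setminus\Gamma$ by setting $q(g)=q(\gamma_g)$, where $\gamma_g\in\Gamma$ is chosen so that $\gamma_g^{-1}g$ moves points by less than $1/200$. For $g\in\mathcal U(D)$ we choose $\gamma_g=1$.

For any $g\in G$, every $\gamma\in\Gamma$ sufficiently close to $g$ satisfies $\|q(\gamma)-q(g)\|\le\eta$. Approximating $g$ and $h$, and hence $gh$, we see that the extension has defect at most $4\eta$. Since $C_0$ does not depend on $m$, it remains only to take $m$ large. ∎

### 6.3 Proof of Theorem 1.6

We may assume that $w\neq1$ is reduced. We may also assume that $F$ has finite rank, by sending unused generators to $1$.

Replace each generator $a$ by a **block** $s_as'_as''_a$ of three new generators. This defines a homomorphism $F\to F'$ with a left inverse. So the image $w'$ of $w$ satisfies $\mathrm{cl}_F(w)\le\mathrm{cl}_{F'}(w')$. Consecutive letters of $w'$ involve different generators. Apply Proposition 6.1 to $w'$, with $i_0$ as in (6.2), and define $\rho$ on $F$ by composition. Put $f=\rho(w)$.

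Suppose that $gfu$ is a product of $k$ commutators in $G$, where $g\in\mathcal F$ and $u\in\mathcal U(D)$. Let $\Gamma$ be generated by the elements occurring in this relation, and let $\mathcal W$ be the union of the orbits of the $e_j$. Below, "few" means at most $k+1$ times a constant depending only on $\Delta$.

*Step 1: A surface.* The relation labels the sides of a polygon with $4k+3$ sides. Label its corners by the partial products, and cut it into $4k+1$ triangles. Gluing the sides with the same label gives an oriented surface whose three boundary sides are labelled $g$, $f$ and $u$.

On a side or diagonal from $x$ to $y$, place the subgraph of $\mathcal K_\tau(x,y)$ spanned by the vertices with $|i|>i_0$. By equivariance, these graphs are compatible with the gluing. The graphs on the sides $g$ and $u$ are empty, and the graph on the side $f$ is the path that spells $w'$. By Proposition 5.2, we can choose $\tau$ so that only few cells are lost in all the triangles together.

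*Step 2: A pairing of the letters.* Start at a cell on the side $f$ and follow the matchings from triangle to triangle. There are finitely many cells, and each has at most one continuation on each of its two sides. So the process ends, either at a lost cell or at another cell on the side $f$. These trajectories are pairwise disjoint.

We obtain an involution $\iota$, defined on all but few cells of the path. Since matchings reverse types and the surface is oriented, $\iota$ sends each letter to an inverse letter. If $\iota$ is defined on an edge and on both its endpoints, then it preserves their incidence.

Delete the cells on which $\iota$ is undefined, together with the edges that thereby lose an endpoint. Few intervals remain, and $\iota$ permutes them by isomorphisms of paths.

*Step 3: Commutator length.* An interval with at least five letters contains a whole block or inverse block. The middle letter of a block determines its left and right neighbours. So $\iota$ reverses the order on such an interval, and the image spells the inverse word. The image is a different interval, because no non-empty reduced word is its own inverse.

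Thus $w'$ is a product of few factors, each of which is either a single letter or a member of a pair of mutually inverse words. Moving one factor to a new position costs one commutator. Hence $w'$ is a product of few commutators and a word with few letters. That word lies in $[F',F']$, so its commutator length is at most its length. This gives $\mathrm{cl}_{F'}(w')\le C(k+1)$, as required. ∎

## 7. Discussion and open questions

### 7.1 The torsion subgroup

Theorem 1.4 falls short of the full isomorphism type of $G^{ab}$, because it does not determine $\mathrm{Tor}$.

**Question 7.1.** Does every non-zero torsion element of $G^{ab}$ have order two?

A torsion subgroup of finite exponent is a direct summand. So a positive answer would give
$$G^{ab}\cong\mathbb Z^{\mathbb N}/\mathbb Z^{(\mathbb N)}\oplus(\mathbb Z/2)^{(\mathfrak c)}.$$
It would also settle a problem about free groups. The proof of Theorem 1.4(b) produces $\ell$-torsion from any sequence of words of unbounded commutator length whose $\ell$-th powers have bounded commutator length. The existence of such a sequence for $\ell=3$ is left open in [BFI].

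### 7.2 Other surfaces and finite energy homeomorphisms

By [ES], an area-preserving embedding of the open disc into a connected open surface induces an isomorphism on the abelianizations of the groups of compactly supported Hamiltonian homeomorphisms. Our descriptions of the abelianization and of its quotients therefore hold for all these surfaces. We do not treat closed surfaces or higher dimensions.

It is asked in [CHS] whether the quotient of $G$ by the finite energy homeomorphisms is torsion-free or divisible. Our examples are hameomorphisms and so have finite energy. They do not decide this question.

## References

- **[BBF]** M. Bestvina, K. Bromberg, K. Fujiwara, *Stable commutator length on mapping class groups*, Ann. Inst. Fourier 66 (2016).
- **[BF]** M. Bestvina, K. Fujiwara, *Bounded cohomology of subgroups of mapping class groups*, Geom. Topol. 6 (2002).
- **[BFI]** L. Bartholdi, D. Fialkovski, S. O. Ivanov, *On commutator length in free groups*, arXiv:1504.04261.
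- **[BHW]** J. Bowden, S. Hensel, R. Webb, *Quasi-morphisms on surface diffeomorphism groups*, J. Amer. Math. Soc. 35 (2022).
- **[Bo]** B. Bowditch, *Uniform hyperbolicity of the curve graphs*, Pacific J. Math. 269 (2014).
- **[BS]** S. Buyalo, V. Schroeder, *Elements of asymptotic geometry*, EMS, 2007.
- **[Bu]** L. Buhovsky, *On two remarkable groups of area-preserving homeomorphisms*, arXiv:2204.08020.
- **[CHMSS1]** D. Cristofaro-Gardiner, V. Humilière, C. Y. Mak, S. Seyfaddini, I. Smith, *Quantitative Heegaard Floer cohomology and the Calabi invariant*, arXiv:2105.11026.
- **[CHMSS2]** D. Cristofaro-Gardiner, V. Humilière, C. Y. Mak, S. Seyfaddini, I. Smith, *Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces*, arXiv:2206.10749.
- **[CHS]** D. Cristofaro-Gardiner, V. Humilière, S. Seyfaddini, *Proof of the simplicity conjecture*, arXiv:2001.01792.
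- **[CHS2]** D. Cristofaro-Gardiner, V. Humilière, S. Seyfaddini, *PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric*, J. Eur. Math. Soc.
- **[Cu]** M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).
- **[ES]** O. Edtmair, S. Seyfaddini, *A universal extension of helicity to topological flows*, arXiv:2508.10609.
- **[Fa]** A. Fathi, *Structure of the group of homeomorphisms preserving a good measure on a compact manifold*, Ann. Sci. École Norm. Sup. 13 (1980).
- **[Fu]** L. Fuchs, *Infinite abelian groups*, Vol. I, Academic Press, 1970.
- **[GG]** J.-M. Gambaudo, É. Ghys, *Commutators and diffeomorphisms of surfaces*, Ergodic Theory Dynam. Systems 24 (2004).
- **[HH]** W. Herfort, W. Hojka, *Cotorsion and wild homology*, Israel J. Math. 221 (2017).
- **[HPW]** S. Hensel, P. Przytycki, R. Webb, *1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs*, J. Eur. Math. Soc. 17 (2015).
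- **[JL]** Y. Jia, Y. Long, *Fine projection complex and subsurface homeomorphisms with positive stable commutator length*, arXiv:2604.12974.
- **[JW]** Y. Jia, R. Webb, *Balanced curves, quasimorphisms, and the equator conjecture*, arXiv:2511.22698.
- **[KM]** O. Kharlampovich, A. Myasnikov, *Implicit function theorem over free groups and genus problem*, in *Knots, braids, and mapping class groups*, AMS/IP Stud. Adv. Math. 24 (2001).
- **[MM]** H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).
- **[MS]** H. Masur, S. Schleimer, *The geometry of the disk complex*, J. Amer. Math. Soc. 26 (2013).
- **[PS1]** L. Polterovich, E. Shelukhin, *Lagrangian configurations and Hamiltonian maps*, Compos. Math. 159 (2023).
- **[PS2]** L. Polterovich, E. Shelukhin, *The space of equators has infinite Hofer's diameter*, arXiv:2610.31940.
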